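\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmrk}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\mass}{\mathbf{M}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\area}{\operatorname{Area}}
\newcommand{\ori}{\operatorname{or}}
\newcommand{\rstr}{\mathbin{\llcorner}}
\newcommand{\cur}[1]{[\![#1]\!]}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The Spherical Plateau Solutions of a Closed Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The spherical Plateau problem minimizes the mass of cycles representing the fundamental class of a manifold in the quotient of a Hilbert sphere by the regular representation. Its solutions are the intrinsic flat limits of minimizing sequences. Song determined their intrinsic geometry for hyperbolic manifolds of dimension at least three and asked for their classification in dimension two.

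Here that classification is obtained. The solutions for a closed oriented surface of genus at least two are exactly the finite area hyperbolic surfaces which occur in the Deligne--Mumford compactification of its moduli space, each with multiplicity one. The distance function is determined as well: it is the arccosine of the Harish-Chandra function of the hyperbolic distance. No assumption is made on the topology or regularity of the cycles in the minimizing sequence.
\end{abstract}

\maketitle

\section{Introduction}

In their work on volume entropy, Besson, Courtois and Gallot attached to a closed oriented manifold $M$ a variational problem which depends only on its topology \cite{BCG91} \cite{BCG95}. The group $\Gamma=\pi_1(M)$ acts on the unit sphere $S^\infty$ of $\ell^2(\Gamma)$. The spherical volume of $M$ is the infimum of the masses of the cycles in $S^\infty/\Gamma$ which represent its fundamental class.

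This quotient is not locally compact, and a minimizing sequence need not converge within it. By Wenger's Compactness Theorem \cite{W11}, however, a subsequence converges in the intrinsic flat sense of Sormani and Wenger \cite{SW}. Song calls the limits spherical Plateau solutions \cite{Song-survey}. He proved that for a negatively curved locally symmetric manifold of dimension at least three, the induced length metric of every solution is a multiple of the locally symmetric metric \cite{Song-survey} \cite{Song-entropy}. For torsion free hyperbolic groups in general, he studied solutions as mass minimizing currents in an ultralimit of $S^\infty/\Gamma$ and showed that they realize the spherical volume \cite{Song-hyp}.

The case of a closed surface $\Sigma$ of genus at least two has remained open. Its spherical volume is known to be $\frac{\pi}{4}|\chi(\Sigma)|$ \cite{BCG91} \cite{BCG95}. But the sharp Jacobian estimate for the barycenter map, on which the higher dimensional results rest, fails in dimension two. Moreover the hyperbolic metric is not unique and can degenerate. Song asked whether the solutions are described by the Deligne--Mumford compactification (see \cite[Question 9]{Song-survey}). The closest result is due to Caniato, Li and Song \cite{CLS}. They characterize the equivariant immersions of the universal cover of $\Sigma$ which attain the least area, for representations weakly equivalent to the regular one, and present this as a step towards the classification. A minimizing sequence of cycles is a less rigid object. Its genus may be unbounded, and a priori it could acquire multiplicity, cancel, collapse, or break into pieces which disappear in the limit.

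In this paper the classification is completed [Theorem~\ref{main}]. The spherical Plateau solutions of $\Sigma$ are precisely the spaces
\[
\big(Y,\ \arccos\Xi(d_h),\ \cur{Y}\big),\qquad
\Xi(t)=\frac1{2\pi}\int_0^{2\pi}(\cosh t-\sinh t\cos u)^{-1/2}\,du .
\]
Here $Y$ is the complement in $\Sigma$ of a possibly empty family of disjoint simple closed geodesics, endowed with any complete hyperbolic metric of finite area, and $d_h$ is the distance of that metric. Distinct components lie at distance $\pi/2$. Thus the solutions are determined up to isometry, and not only through their length metrics.

The argument starts from the calibration by the Euler class introduced in \cite{BCG95}. Its calibrated planes are tangent to an explicit foliation of a Hilbert sphere by hyperbolic planes, whose charts obey uniform bounds [Lemmas~\ref{leaves}--\ref{charts}]. These charts are passed to the limit as in Sormani's Arzel\`a--Ascoli Theorem \cite{Sormani}. It follows that the noncollapsed part of a solution is a finite union of hyperbolic surfaces with multiplicities [Theorem~\ref{structure}].

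Theorem~\ref{dust} shows that the noncollapsed points which disappear in the limit carry no mass. This is used to prove that the cusps of the limit cancel one another in $\Sigma$ [Lemma~\ref{cancel}]. Consequently the components tile $\Sigma$ and all multiplicities equal one [Theorem~\ref{tiling}].

In Section~\ref{sect-main} different leaves are shown to be orthogonal, which gives the distance function, and every surface on the list is realized. The last section contains a stability statement, an example and some remarks.

\section{Background}

This section collects the facts about currents and hyperbolic surfaces which are needed later. A nonprincipal ultrafilter $\omega$ on $\mathbb N$ is fixed throughout. Limits in the index $n$, including the symbol $o(1)$, are taken along $\omega$, and ``for most $n$'' means for all $n$ in a set belonging to $\omega$. The open $r$-neighborhood of a point or set $A$ is written $B(A,r)$.

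\subsection{Review of Integral Currents}

Currents are those of Ambrosio and Kirchheim \cite{AK}. The mass measure of $C$ is $\|C\|$ and its mass is $\mass(C)$. If $C$ is an integral cycle and $\psi$ is Lipschitz, then for almost every $s$ the slice $\langle C,\psi,s\rangle=\partial(C\rstr\{\psi<s\})$ is an integral cycle, and
\begin{equation}\label{slicing}
\int\|\langle C,\psi,s\rangle\|\,ds=\|C\rstr d\psi\|\le \operatorname{Lip}(\psi)\,\|C\| .
\end{equation}

An integral $2$-current $C$ in a Hilbert manifold has, at $\|C\|$-almost every point, density at least one and an oriented unit tangent $2$-vector $\tau$. One has
\[
C(\chi,\pi_1,\pi_2)=\int\chi\,(d\pi_1\wedge d\pi_2)(\tau)\,d\|C\|
\]
by \cite[Section 9]{AK}. Smooth forms are integrated over compactly supported integral currents in the same way. Stokes' formula holds for them, as one sees by projecting locally to finite dimensional subspaces.

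The following theorem from \cite{BDP} will be applied several times.

\begin{thm}[Bonicatto--Del Nin--Pasqualetto]\label{loops}
An integral $1$-cycle in a complete metric space is a countable sum of closed Lipschitz curves whose length measures add up to its mass measure.
\end{thm}

\subsection{Review of Intrinsic Flat Convergence}

An integral current, together with the restricted distance on its set of points of positive lower density, is an integral current space \cite{SW}. Wenger's Compactness Theorem \cite{W11} states that a sequence of such spaces with bounded diameter, mass and boundary mass subconverges in the intrinsic flat distance $d_{\mathcal F}$.

\begin{thm}[Sormani--Wenger {\cite[Theorems 4.2 and 4.3]{SW}}]\label{common}
Suppose the spaces defined by integral currents $C_n$ converge in $d_{\mathcal F}$ to $(X,d,T)$, possibly the zero space. Then the sets $\spt C_n$ and the completion $\bar X=\spt T$ have distance preserving embeddings into one complete separable space $Z$ in which $C_n-T=U_n+\partial V_n$, where $U_n$ and $V_n$ are integral currents whose masses tend to zero.
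\end{thm}

Mass is lower semicontinuous on open subsets of $Z$. Hence every $x\in\bar X$ is a limit of points $x_n\in\spt C_n$, as in \cite{Sormani}. The next lemma is a form of the Arzel\`a--Ascoli Theorem of \cite{Sormani} in which the currents are evaluated on the converging functions. Functions given on a subset of $Z$ are first extended to $Z$ with the same bounds.

\begin{lem}\label{AA}
In the setting of Theorem~\ref{common}, with $2$-dimensional currents, let $\chi_n,\pi_n,\pi'_n$ be uniformly bounded and uniformly Lipschitz functions on $Z$, with pointwise limits $\chi,\pi,\pi'$ along $\omega$. Then
\[
C_n(\chi_n,\pi_n,\pi'_n)=T(\chi_n,\pi_n,\pi_n')+o(1)=T(\chi,\pi,\pi')+o(1).
\]
\end{lem}

\begin{proof}
The first difference is at most a constant times $\mass(U_n)+\mass(V_n)$. Since $Z$ is separable, pointwise convergence is metrizable on the functions with the given bounds. On triples of such functions $T$ is sequentially continuous \cite[Theorem 3.5]{AK}, hence continuous.
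\end{proof}

\begin{lem}\label{uniform}
Let $K$ be a compact oriented Riemannian surface, possibly with boundary. Let $F_k$ and $F$ be uniformly Lipschitz maps from $K$ to metric spaces such that $d(F_kx,F_ky)\to d(Fx,Fy)$ uniformly. Then $F_{k\#}\cur K\to F_\#\cur K$ in $d_{\mathcal F}$.
\end{lem}

\begin{proof}
The maps $x\mapsto d(F_kx,F_k(\cdot))$ parametrize isometric copies of $F_k(K)$ in $\ell^\infty(K)$. They are uniformly Lipschitz and converge uniformly. The linear homotopies to the limit, applied to $K$ and to $\partial K$, therefore have masses tending to zero.
\end{proof}

\subsection{Review of the Spherical Plateau Problem}

Write $\Sigma=\D/\Gamma$, where $\D$ is the Poincar\'e disc of curvature $-1$ with boundary circle $S^1$. Let $S^\infty$ be the unit sphere of the real space $\ell^2(\Gamma)$ with its angular distance, and give $S^\infty/\Gamma$ the quotient distance. Any equivariant Lipschitz map $\D\to S^\infty$ pushes $\cur\Sigma$ forward to a cycle in $S^\infty/\Gamma$. A compactly supported integral cycle \emph{represents $\Sigma$} if it differs from this one by the boundary of a compactly supported integral current.

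The infimum of the masses of such cycles is
\[
V_0=\tfrac18\area(\Sigma)=\tfrac\pi4|\chi(\Sigma)|.
\]
This result of Besson, Courtois and Gallot is also recovered below. A sequence of cycles representing $\Sigma$ is \emph{minimizing} if its masses converge to $V_0$.

\begin{defn}[Song]
A spherical Plateau solution of $\Sigma$ is an intrinsic flat limit of a minimizing sequence.
\end{defn}

\subsection{Nodal Surfaces}

Let $P(z,\xi)=(1-|z|^2)/|\xi-z|^2$ be the Poisson kernel, and let $d_h$ denote hyperbolic distance. Then
\begin{equation}\label{Xi}
\Xi(d_h(z,w))=\frac1{2\pi}\int_0^{2\pi}\sqrt{P(z,e^{iu})P(w,e^{iu})}\,du .
\end{equation}
The function $\Xi$ is positive and solves $(\Xi'\sinh t)'=-\frac14\Xi\sinh t$. It decreases strictly from $1$ to $\Xi(\infty)=0$, and $\arccos\Xi(t)\sim t/\sqrt8$ as $t\to0$.

\begin{defn}
A nodal surface of type $\Sigma$ is a complete oriented hyperbolic surface $Y$ of finite area with an orientation preserving homeomorphism to the complement in $\Sigma$ of a possibly empty family of disjoint simple closed geodesics. With $d_h=\infty$ between different components, set
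\[
\mathcal P(Y)=\big(Y,\arccos\Xi(d_h),\cur Y\big).
\]
\end{defn}

Nodal surfaces are the smooth parts of the stable curves which make up the Deligne--Mumford compactification. By (\ref{Xi}), $\arccos\Xi(d_h)$ is a metric. It is complete, and $\mathcal P(Y)$ has mass $\area(Y)/8=V_0$.

\subsection{The Thin Part}

It is convenient to enlarge the sphere. Give $\Gamma\times S^1$ the measure $\nu$ which restricts on $\{\gamma\}\times S^1$ to the visual probability measure of the point $\gamma(0)$. The diagonal action of $\Gamma$ preserves $\nu$. The real Hilbert space $H=L^2(\nu)$ is a multiple of the regular representation, and it contains $\ell^2(\Gamma)$ as the functions of the first variable.

Let $\Sp$ be the unit sphere of $H$ and let $Q=\Sp/\Gamma$. The inclusion $S^\infty/\Gamma\subset Q$ preserves distances. The function
\[
\iota(f)=\inf_{\gamma\ne1}d(f,\gamma f)
\]
is positive and $2$-Lipschitz, and it descends to $Q$. If $4r<\iota(f)$, then $B(f,r)$ projects isometrically onto a ball in $Q$. Put $\eps_0=\pi/6$.

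\begin{lem}\label{thin}
The set $\{\iota<\eps_0\}\subset Q$ is a disjoint union of open sets $W_A=\tilde W_A/A$. Here $A$ runs over representatives of the conjugacy classes of maximal cyclic subgroups of $\Gamma$, and $\tilde W_A\subset\Sp$ is open and $A$-invariant.
\end{lem}

\begin{proof}
Let $\tilde W_A$ consist of those $f$ moved less than $\eps_0$ by some nontrivial element of $A$. Two noncommuting elements $\gamma,\gamma'\in\Gamma$ generate a subgroup of infinite index, so they are a basis of a free group. Kesten's computation of the spectral radius \cite{Kesten} gives $\langle\gamma f,f\rangle+\langle\gamma'f,f\rangle\le\sqrt3=2\cos\eps_0$. Thus the sets $\tilde W_A$ of distinct maximal cyclic subgroups are disjoint. Finally, each $A$ is its own normalizer.
\end{proof}

\section{A Calibration and its Leaves}

The three lemmas of this section describe a foliation of $\Sp$ to which almost minimizing cycles are almost tangent.

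For $f\in\Sp$ let $\mu_f$ be the projection of $f^2\nu$ to $S^1$. It is an absolutely continuous probability measure, and $\mu_{\gamma f}=\gamma_*\mu_f$. Fix $o\in S^1$ and define
\[
U_f(\theta)=\exp\big(2\pi i\,\mu_f([o,\theta))\big).
\]
This is a continuous monotone circle map of degree one which pushes $\mu_f$ to the uniform measure. It satisfies $\|U_f-U_g\|_\infty\le4\pi|f-g|$. Regarding $U_f$ as a function on $\Gamma\times S^1$, set
\[
\Phi(f,z)=P(z,U_f)^{1/2}f,\qquad z\in\D .
\]
The set $\Phi(f,\D)$ is the \emph{leaf} through $f$. Changing $o$ only rotates the parameter $z$. Let $M_a$ be the automorphism of $\D$ with $M_a(a)=0$ and $M_a(1)=1$.

\begin{lem}\label{leaves}
The following hold for all $f,g\in\Sp$.
\begin{enumerate}
\item $\langle\Phi(f,z),\Phi(f,w)\rangle=\Xi(d_h(z,w))$.
\item $U_{\Phi(f,a)}=M_a\circ U_f$ and $\Phi(\Phi(f,a),z)=\Phi(f,M_a^{-1}z)$.
\item For $\gamma\in\Gamma$ there is a unit complex number $c$ with $U_{\gamma f}\circ\gamma=c\,U_f$ and $\gamma\Phi(f,z)=\Phi(\gamma f,cz)$. If $\gamma o=o$ then $c=1$.
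\item There is a constant $L_z$, increasing in $|z|$ and depending on nothing else, such that $|\Phi(f,z)-\Phi(g,z)|\le L_z|f-g|$ and $\iota(f)\le L_z\,\iota(\Phi(f,z))$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is (\ref{Xi}). Part (2) follows from $|M_a'|=P(a,\cdot)$ on $S^1$ and $P(z,M_a\xi)\,|M_a'(\xi)|=P(M_a^{-1}z,\xi)$. Part (3) holds with $c=U_{\gamma f}(\gamma o)$. The first inequality in (4) follows from the bound on $U_f-U_g$.

For the second, let $g=\Phi(f,z)$ and $\gamma\neq1$. Move $o$ to a fixed point of $\gamma$. By (2), $f=\Phi(g,z')$ for some $z'$ with $|z'|=|z|$. By (3), $\gamma f=\Phi(\gamma g,z')$. Hence $|\gamma f-f|\le L_z|\gamma g-g|$. Enlarging $L_z$ accounts for the passage to angular distance.
\end{proof}

The leaves therefore partition $\Sp$, are permuted by $\Gamma$, and are copies of $\D$ with one eighth of its metric tensor. Write $U_f=e^{iu}$. The functions
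\[
c_k=\sqrt2\cos(ku)f,\qquad s_k=\sqrt2\sin(ku)f,\qquad k\ge1,
\]
are orthonormal, and $(c_1,s_1)$ is an oriented basis of the tangent plane to the leaf at $f$. Let $\Pi$ be the orthogonal projection onto this plane.

Let $\ori(\theta_0,\theta_1,\theta_2)\in\{0,\pm1\}$ be the cyclic orientation of a triple in $S^1$. For $\alpha,\alpha'\in L^1(\nu)$ put
\[
b_o(\alpha,\alpha')=\iint\ori(o,\theta,\theta')\,\alpha(\gamma,\theta)\,\alpha'(\gamma',\theta')\,d\nu\,d\nu .
\]
Define smooth forms on $\Sp$ by
\[
\beta_o|_f(v)=\tfrac\pi4\,b_o(f^2,fv),\qquad \Omega|_f(v,w)=d\beta_o|_f(v,w)=\pi\,b_o(fv,fw).
\]
Since $\ori$ is a cocycle, $b_o$ is independent of $o$ on functions of mean zero. Thus $\Omega$ is $\Gamma$-invariant and descends to a closed form on $Q$. It is the calibration of \cite{BCG95}, for which a quantitative estimate is needed here.

\begin{lem}\label{calib}
Let $\tau=v\wedge w$, where $v,w$ are orthonormal and tangent to $\Sp$ at $f$. Then $\Omega(\tau)\le1$. With $E(\tau)=(1-\Omega(\tau))^{1/2}$ one has
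\[
|v-\Pi v|^2+|w-\Pi w|^2\le4E^2,\qquad \langle\tau,c_1\wedge s_1\rangle\ge1-2E^2 .
\]
Every cycle $C$ representing $\Sigma$ satisfies $C(\Omega)=V_0$, and so
\begin{equation}\label{deficit}
\int E^2\,d\|C\|=\mass(C)-V_0 .
\end{equation}
\end{lem}

\begin{proof}
For $\mu_f\times\mu_f$-almost every pair one has $\ori(o,\theta,\theta')=\operatorname{sign}(u'-u)$, where $u,u'\in[0,2\pi]$. Let $\bar v(u)$ and $\bar w(u)$ be the conditional expectations of $v/f$ and $w/f$ given $u$, under $f^2\nu$. Both have mean zero. Therefore
\[
\Omega(v,w)=\frac1{2\pi}\int_0^{2\pi}\Big(\int_0^u\bar v\Big)\bar w(u)\,du=\sum_{k\ge1}\frac1k\,\langle\tau,c_k\wedge s_k\rangle .
\]
Put $e^2=|v-\Pi v|^2+|w-\Pi w|^2$. The term $k=1$ is at most $1-e^2/2$. The remaining terms add up to at most $e^2/4$, by Bessel's inequality. This gives $1-\Omega(\tau)\ge e^2/4$, and both estimates follow.

By Stokes' formula it suffices to compute $C(\Omega)$ for the image of an equivariant map $F:\D\to\Sp$. The form $\Omega$ is the pullback under $f\mapsto\mu_f$ of the invariant constant form $\frac\pi4b_o$ on the convex set of probability densities on $S^1$. A linear homotopy replaces $\mu_{F(z)}$ by the visual measure of $z$. At $z=0$ the partial derivatives of $P$ are $2\cos\theta$ and $2\sin\theta$, so the pullback is $\frac12dx\wedge dy$. By M\"obius invariance it is one eighth of the hyperbolic area form everywhere.
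\end{proof}

\begin{lem}\label{charts}
There are absolute constants $L,\kappa>0$ with the following property. For each $f_0\in\Sp$ there are smooth $L$-Lipschitz maps
\[
R:B(f_0,\tfrac1{10})\to\Sp,\qquad \zeta=\zeta_1+i\zeta_2:B(f_0,\tfrac1{10})\to\{|z|\le1-\kappa\}
\]
with $R(f_0)=f_0$, $\zeta(f_0)=0$ and $f=\Phi(R(f),\zeta(f))$. The map $R$ is constant on leaves. On every oriented tangent plane $\tau$,
\begin{equation}\label{chart-est}
\big|dR|_\tau\big|\le L\,E(\tau),\qquad (d\zeta_1\wedge d\zeta_2)(\tau)\ge\kappa-L\,E(\tau).
\end{equation}
\end{lem}

\begin{proof}
Choose points $\theta_0=o,\theta_1,\theta_2$ cutting $S^1$ into three arcs of $\mu_{f_0}$-measure $1/3$. For $f$ in the ball, each arc has $\mu_f$-measure at least $1/3-1/5$. Let $a(f)$ be the center of the ideal triangle with vertices $U_f(\theta_j)$. It is a fixed smooth function of the three measures, and it ranges in a fixed compact subset of $\D$. Put
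\[
R(f)=\Phi(f,a(f)),\qquad \zeta(f)=M_{a(f)}(0).
\]
Then $f=\Phi(R(f),\zeta(f))$ by Lemma~\ref{leaves}(2). The map $f\mapsto\mu_f([o,\cdot))$ is a bounded quadratic map into $L^\infty$. Hence $R$ and $\zeta$ are smooth, with absolute bounds on their derivatives.

The point $R(f)$ is the only point of the leaf through $f$ which gives equal measure to the three arcs. So $R$ is constant on leaves, and $dR\circ\Pi=0$. On a leaf, $\zeta$ inverts $\Phi(R,\cdot)$, whence $(d\zeta_1\wedge d\zeta_2)(c_1,s_1)=2(1-|\zeta|^2)^2$. Now (\ref{chart-est}) follows from Lemma~\ref{calib}.
\end{proof}

\section{Limits of Minimizing Sequences}\label{sect-limits}

From here until Section~\ref{sect-main}, $C_n$ is a minimizing sequence converging to $(X,d,T)$, and $Z$ is as in Theorem~\ref{common}. Then $\partial T=0$ and $\mass(T)\le V_0$. By (\ref{deficit}),
\begin{equation}\label{small}
\int (E+E^2)\,d\|C_n\|=o(1).
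\end{equation}

As in \cite{W14} and \cite{Song-hyp}, the limit is placed in an ultralimit. Let $\Sp_\omega\subset H_\omega$ and $Q_\omega$ be the metric ultrapowers of $\Sp\subset H$ and $Q$. Let $G$ be the group of sequences in $\Gamma$, modulo equality for most $n$. Then $Q_\omega=\Sp_\omega/G$, and the distance between two orbits is attained.

The maps $\Phi$ and $\iota$ pass to the ultrapowers. By Lemma~\ref{leaves}, the leaves partition $\Sp_\omega$ and are permuted by $G$. For $f\in\Sp_\omega$ let $e_f:\D\to Q_\omega$ be the projection of $\Phi(f,\cdot)$. Sending $x\in\bar X$ to a sequence $x_n\in\spt C_n$ which converges to it preserves distances. In this way $\bar X$ is regarded as a closed subset of $Q_\omega$ as well as of $Z$. Set
\[
Y=\{x\in\bar X:\ \iota(x)>0\}.
\]

\begin{thm}\label{structure}
The set $Y$ has finitely many components $Y_j$. Each is the image $e_f(\D)$ of a leaf and is thereby identified with a finite area hyperbolic surface $\D/\Lambda_j$, where $\Lambda_j\subset G$ is the stabilizer of the leaf. There are integers $m_j\ge1$ such that
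\begin{equation}\label{area-bound}
T\rstr Y=\sum_jm_j\cur{Y_j},\qquad \sum_jm_j\area(Y_j)\le\area(\Sigma).
\end{equation}
If $f=(f_n)$ and $\lambda=(\lambda_n)\in\Lambda_j$, then
\begin{equation}\label{semi}
\|U_{f_n}\circ\lambda_n-\lambda\circ U_{f_n}\|_\infty=o(1),
\end{equation}
where $\lambda$ also denotes the corresponding automorphism of $\D$.
\end{thm}

\begin{rmrk}
At this stage $Y$ could be empty, and $T$ could have mass on $\{\iota=0\}$. These possibilities are excluded in Corollary~\ref{nonempty} and Theorem~\ref{tiling}.
\end{rmrk}

\begin{proof}[Proof of Theorem~\ref{structure}]
The first task is to show that near a point $x\in Y$ the current $T$ is a positive multiple of a single leaf. Take $x_n\to x$ with lifts $f_n\in\Sp$, and put $f=(f_n)$. Fix $r<\min\{\iota(x)/4,1/10\}$. For most $n$, the maps $R_n,\zeta_n$ of Lemma~\ref{charts} centered at $f_n$ are defined on $B(x_n,r)\subset Q$. Their limits are Lipschitz maps $R$ and $\zeta$ on $B(x,r)\subset Q_\omega$, with values in $\Sp_\omega$ and $\D$. They satisfy
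\begin{equation}\label{recover}
y=e_{R(y)}(\zeta(y)).
\end{equation}

For $g=(g_n)\in H_\omega$ let $\varphi_g=|R-g|$, the limit of the functions $|R_n-g_n|$. Let $\chi\ge0$ be Lipschitz with support in a smaller concentric ball of $Z$, and let $\pi$ be bounded and Lipschitz. Lemma~\ref{AA}, (\ref{chart-est}), (\ref{small}) and lower semicontinuity of mass give
\begin{equation}\label{limit-est}
T(\chi,\varphi_g,\pi)=0,\qquad T(\chi,\zeta_1,\zeta_2)\ge\kappa\int\chi\,d\|T\| .
\end{equation}
Both relations extend to bounded Borel functions $\chi\geq0$ vanishing outside $B(x,r)$.

By (\ref{recover}), for small $\delta$ the neighborhood
\[
O=\{y\in\bar X\cap B(x,r):\ |\zeta(y)|<\delta,\ |R(y)-f|<\delta\}
\]
lies in $B(x,r/2)$. Define a finite positive measure on $H_\omega$ by
\[
m(A)=(\pi\delta^2)^{-1}\,T(1_{O\cap R^{-1}A},\zeta_1,\zeta_2).
\]
Consider a ball $A=B(g,t)\subset B(f,\delta)$ in $H_\omega$. By (\ref{slicing}) and the first part of (\ref{limit-est}), for almost every $t$ the current $T\rstr\{\varphi_g<t\}$ has no boundary in $B(x,r)$. Hence the integer rectifiable current $\zeta_\#(T\rstr(O\cap R^{-1}A))$ has no boundary in the disc $\D_\delta=\{|z|<\delta\}$. By the constancy theorem it equals $m(A)\cur{\D_\delta}$, and $m(A)$ is an integer.

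If $g=R(y)$ with $y\in O$, then $m(A)>0$ by the second part of (\ref{limit-est}), because $y\in\spt T$. Letting $t\to0$ shows that $g$ is an atom of $m$ of mass at least one. Thus $R(O)$ is finite, and after decreasing $\delta$ one has $R(O)=\{f\}$. It now follows from (\ref{recover}) that $T\rstr O$ is a positive integer multiple of $e_{f\#}\cur{\D_\delta}$, and that $O=e_f(\D_\delta)$.

By Lemma~\ref{leaves}(4), $\iota>0$ on all of $e_f(\D)$. The set $e_f^{-1}(\bar X)$ is closed, and it is open by what has just been shown. So $e_f$ is a local homeomorphism from $\D$ into $Y$, along which the multiplicity is constant. Two images of leaves are equal or disjoint, so these images are the components of $Y$.

An element of $G$ which carries one point of the leaf to another belongs to its stabilizer $\Lambda$. Suppose that $\lambda f=\Phi(f,a)$, and let $c$ be the limit of the constants of Lemma~\ref{leaves}(3) for $\lambda_n$ and $f_n$. Parts (2) and (3) of that lemma give
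\[
\lambda\Phi(f,z)=\Phi(f,M_a^{-1}(cz)),\qquad M_a\circ U_{f_n}\circ\lambda_n=c\,U_{f_n}+o(1).
\]
Thus $\Lambda$ acts on $\D$ by automorphisms and (\ref{semi}) holds. Since $\iota>0$ on the leaf, the action is free and discrete, and $e_f(\D)=\D/\Lambda$.

A component $Y_j$ carries mass $m_j\area(Y_j)/8$, which gives (\ref{area-bound}). Each component has area at least $2\pi$, so there are finitely many.
\end{proof}

\section{Disappearing Points}

Points may disappear under intrinsic flat convergence. The theorem of this section says that, away from the region where $\iota$ is small, those which do so carry no mass.

\begin{thm}\label{dust}
Let $\eps,t>0$. Let $D_n$ be the set of $q\in\spt C_n$ with $\iota(q)\ge\eps$ whose distance in $Z$ from $\{x\in\bar X:\iota(x)\ge\eps/2\}$ is at least $t$. Then $\|C_n\|(D_n)=o(1)$.
\end{thm}

\begin{rmrk}
The first half of the proof is a variant of the Bolzano--Weierstrass Theorem in \cite{Sormani}. The second half uses the stopping radius from the isoperimetric arguments of Gromov \cite{Gromov} and Wenger \cite{W05}.
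\end{rmrk}

\begin{proof}[Proof of Theorem~\ref{dust}]
Fix $r<\min\{\eps/10,t/3,1/30\}$ and take any $q_n\in D_n$. Let $\zeta_n$ be the chart centered at a lift of $q_n$. Let $\chi_n$ be a $1/r$-Lipschitz cutoff equal to one on $B(q_n,r)$ and to zero outside $B(q_n,2r)$. By (\ref{chart-est}), (\ref{small}) and Lemma~\ref{AA},
\[
\kappa\,\|C_n\|(B(q_n,r))\le C_n(\chi_n,\zeta_{n,1},\zeta_{n,2})+o(1)\le L^2\,\|T\|(B(q_n,2r))+o(1).
\]
Suppose the left side has a positive limit. Since $\|T\|$ is tight, the balls $B(q_n,2r)$ meet a fixed compact subset of $\bar X$ for most $n$. So there is $y\in\bar X$ with $\lim d(q_n,y)\le2r<t$. But then $\iota(y)\ge\eps-4r>\eps/2$, contrary to the definition of $D_n$. Hence
\begin{equation}\label{sup}
\sup_{q\in D_n}\|C_n\|(B(q,r))=o(1).
\end{equation}

Put $\eta=1/64$. For $q\in D_n$ let $s=s(q)$ be the supremum of the radii $s\le r$ with $\|C_n\|(B(q,s))\ge\eta s^2$. This is positive almost everywhere. By (\ref{sup}) it is less than $r/10$ on $D_n$, for most $n$. Thus
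\[
\|C_n\|(B(q,s))\ge\eta s^2,\qquad\|C_n\|(B(q,ks))\le\eta k^2s^2\quad(1<k\le10).
\]
By (\ref{slicing}) there is $s'\in(s,2s)$ such that $\partial(C_n\rstr B(q,s'))$ has mass at most $4\eta s$.

The ball $B(q,s')$ lifts to $\Sp$, where $\Omega=d\beta_o$. The map $f\mapsto\beta_o|_f$ is $\frac{3\pi}{4}$-Lipschitz into the dual of $H$, and constant forms integrate to zero over loops. So the integral of $\beta_o$ over a loop of length $\ell$ is at most $2\ell^2$. By Theorem~\ref{loops},
\[
(C_n\rstr B(q,s'))(\Omega)\le2(4\eta s)^2=\eta s^2/2 .
\]
It follows that $\int_{B(q,2s)}E^2\,d\|C_n\|\ge\eta s^2/2\ge\|C_n\|(B(q,10s))/200$. By Vitali's covering lemma there is a disjoint family of the balls $B(q,2s)$ whose fivefold enlargements cover almost all of $D_n$. Therefore $\|C_n\|(D_n)\le200\int E^2\,d\|C_n\|=o(1)$.
\end{proof}

\begin{cor}\label{nonempty}
The set $Y$ is not empty.
\end{cor}

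\begin{proof}
Otherwise $\|C_n\|(\{\iota\ge\eps_0/2\})=o(1)$ by Theorem~\ref{dust}. So there are $b_n\in(\eps_0/2,\eps_0)$ such that $B_n=C_n\rstr\{\iota<b_n\}$ has $\mass(\partial B_n)=o(1)$ and $B_n(\Omega)=V_0+o(1)$. For each set $W_A$ of Lemma~\ref{thin}, choose $o$ to be a fixed point of $A$. Then $\beta_o$ descends to $W_A$ as a primitive of $\Omega$ of norm at most $\pi/4$. Hence $|B_n(\Omega)|\le\mass(\partial B_n)=o(1)$, a contradiction.
\end{proof}

\section{Matching the Cusps}

In this section the topology of $Y$ is identified.

\begin{thm}\label{tiling}
The surface $Y$ is a nodal surface of type $\Sigma$, and $T=\cur Y$.
\end{thm}

Each group $\Lambda_j$ is finitely presented. Its inclusion into $G$ is therefore given, for most $n$, by homomorphisms $\rho_n:\Lambda_j\to\Gamma$. Two lemmas about these homomorphisms precede the proof.

\begin{lem}\label{fuchsian}
The following hold for most $n$.
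\begin{enumerate}
\item If $Y_j$ is closed, then $Y=Y_j$, $m_j=1$, and $\rho_n$ is an isomorphism of degree one.
\item If $Y_j$ has cusps, then $\rho_n$ is injective. It is induced by an orientation preserving homeomorphism from $Y_j$ onto the interior of the compact surface $N_j=\Delta_j/\rho_n(\Lambda_j)$, where $\Delta_j$ is the convex hull of the limit set of $\rho_n(\Lambda_j)$.
\end{enumerate}
In both cases there is a continuous monotone circle map $h_n$ of degree one with $h_n\circ\rho_n(\lambda)=\lambda\circ h_n$ for all $\lambda\in\Lambda_j$. It is constant on each interval complementary to the limit set.
\end{lem}

\begin{proof}
Let $f=(f_n)$ define $Y_j$. Observe that if $U_{f_n}$ sends a triple to three distinct points, then it preserves the orientation of that triple.

(1) For any $\xi\in S^1$, the cocycle $\pi\ori(\lambda_0\xi,\lambda_1\xi,\lambda_2\xi)$ is the signed area of an ideal triangle and represents the area class. Choose $\xi$ with trivial stabilizer in $\Lambda_j$, and choose $\theta_n$ with $U_{f_n}(\theta_n)=\xi$. By (\ref{semi}), $U_{f_n}(\rho_n(\lambda)\theta_n)\to\lambda\xi$ for each $\lambda$. So for most $n$ the cocycles defined by $\xi$ and by $\theta_n$ agree on the finitely many triples in a fundamental cycle of $\Lambda_j$. This gives $\area(Y_j)=\deg(\rho_n)\area(\Sigma)$.

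By (\ref{area-bound}) the degree is one, $m_j=1$, there are no other components, and $Y_j$ has the genus of $\Sigma$. A homomorphism of degree one is surjective, and surface groups are Hopfian. So $\rho_n$ is an isomorphism, and $h_n$ is the boundary homeomorphism of its inverse.

(2) Lift an ideal triangulation of $Y_j$ with vertices at the cusps to $\D$. For a vertex $\xi$, let $p_\xi$ be the generator of its stabilizer which turns the circle in the positive direction. These elements form finitely many conjugacy classes, so for most $n$ all the $\rho_n(p_\xi)$ are nontrivial. Let $v_n(\xi)$ be the attracting fixed point of $\rho_n(p_\xi)$. The map $v_n$ is equivariant. By (\ref{semi}), the limit of $U_{f_n}(v_n(\xi))$ is fixed by $p_\xi$, and so equals $\xi$. There are finitely many orbits of triangles. Hence, for most $n$, the map $v_n$ sends every triangle to a nondegenerate ideal triangle of the same orientation.

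Adjacent image triangles thus lie on opposite sides of their common edge. Since the dual graph is a tree, the image triangles tile an open convex set, and $v_n$ preserves cyclic order. This yields an equivariant orientation preserving homeomorphism from $\D$ onto that convex set. In particular $\rho_n$ is injective. The convex set is invariant and its vertices lie in the limit set, so it is the interior of $\Delta_j$. The quotient $N_j$ is compact because $\rho_n(\Lambda_j)$ is finitely generated and has no parabolic elements. Finally, the vertices are dense in $S^1$, so $v_n^{-1}$ extends to the required map $h_n$.
\end{proof}

Assume now that every component has cusps. Parabolic elements have small displacement far out in their cusps. One may therefore remove from $Y$ open horocyclic neighborhoods of the cusps on whose closures $\iota<\eps_0/4$. Call the remaining compact surface $K$. For a component $c$ of $\partial K$, with the boundary orientation, let $m_c$ be the multiplicity of $T$ along $c$, and let $p_c\in\Lambda_j$ represent $c$.

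For $\gamma\in\Gamma$ let $[\gamma]$ be its closed geodesic, viewed as an integral cycle in $\Sigma$. It depends only on the conjugacy class, and $[\gamma^k]=k[\gamma]$ for all integers $k$. A loop $\ell$ in $Q$ determines a conjugacy class in $\Gamma$, and hence a cycle $[\ell]$.

\begin{lem}\label{cancel}
For most $n$ one has $\sum_cm_c[\rho_n(p_c)]=0$.
\end{lem}

\begin{proof}
Let $\eps=\min_K\iota\in(0,\eps_0/4)$, and let $\psi$ be the distance from $K$ in $Z$. Each $c$ is a bi-Lipschitz circle. So for some $\delta<\eps/100$ the sets $B(c,3\delta)\subset Z$ are disjoint and have Lipschitz retractions $\pi_c$ onto $c$ which move points less than $\eps/10$. Since $K\setminus\partial K$ is open in $\bar X$, there is $t<\delta/2$ with
\begin{equation}\label{collar}
\bar X\cap\{0<\psi<3t\}\subset B(\partial K,\delta/2).
\end{equation}
By compactness of $K$, for most $n$ one has $\iota\ge\eps/2$ on $\spt C_n\cap B(K,2\delta)$, and $\iota<\eps_0/2$ on $\spt C_n\cap B(\partial K,2\delta)$.

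First $C_n$ is cut near $K$. By (\ref{collar}), the set $\{t<\psi<2t\}\setminus B(\partial K,\delta)$ has distance at least $t$ from $\bar X$. Its $\|C_n\|$-measure is $o(1)$ by Theorem~\ref{dust}. Slice $C_n$ and the currents $U_n,V_n$ of Theorem~\ref{common} by $\psi$. This gives $s_n\in(t,2t)$ such that $\sigma_n=\langle C_n,\psi,s_n\rangle$ has mass $o(1)$ outside $B(\partial K,\delta)$, and has flat distance $o(1)$ from $\langle T,\psi,s_n\rangle$.

Decompose $\sigma_n$ by Theorem~\ref{loops}, and call a loop a \emph{$c$-loop} if it meets $B(c,\delta)$. For most $n$ every $c$-loop stays in $B(c,2\delta)$. The loops which are not $c$-loops for any $c$ have total length $o(1)$.

Let $\alpha$ be the pullback under $\pi_c$ of the angle form of period one, multiplied by a Lipschitz cutoff equal to one on $B(c,2\delta)$ and supported in $B(c,3\delta)$. By (\ref{collar}), $\langle T,\psi,s_n\rangle$ is homologous to $\sum m_c\cur c$ within $B(\partial K,\delta)$, so its value on $\alpha$ is $m_c$. Hence $\sigma_n(\alpha)=m_c+o(1)$. Degrees are integers, so for most $n$
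\[
\sum_{c\text{-loops }\ell}\deg(\pi_c\circ\ell)=m_c .
\]

Lift $c$ to a path in $\D$ from $z$ to $p_cz$, apply $\Phi(f_n,\cdot)$, and project to $Q$. After adding a segment of length $o(1)$ one obtains a loop $c_n$ in the class of $\rho_n(p_c)$. These loops converge to $c$ in $Q_\omega$. So every point $q$ of a $c$-loop lies within $\eps/10+o(1)<\iota(q)/2$ of the point of $c_n$ corresponding to $\pi_c(q)$. Short geodesics then give a free homotopy, whence $[\ell]=\deg(\pi_c\circ\ell)\,[\rho_n(p_c)]$. Let $\sigma_n'$ be the sum of the $c$-loops over all $c$. It follows that
\begin{equation}\label{sum}
\sum_{\ell\text{ in }\sigma_n'}[\ell]=\sum_cm_c[\rho_n(p_c)] .
\end{equation}

Next $C_n$ is cut along a level set of $\iota$. Since $K$ contains $\bar X\cap\{\iota\ge\eps_0/4\}$, Theorem~\ref{dust} shows that $\{\psi\ge t,\ \iota\ge\eps_0/2\}$ has $\|C_n\|$-measure $o(1)$. So for suitable $b_n\in(\eps_0/2,\eps_0)$ the current $B_n=C_n\rstr\{\psi\ge s_n,\ \iota<b_n\}$ satisfies
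\[
-\partial B_n=\sigma_n'+\sigma_n'',
\]
where $\sigma_n''$ is an integral cycle of mass $o(1)$ supported in $\{\eps/2\le\iota\le b_n\}$. For most $n$ the loops of $\sigma''_n$ are shorter than $\eps/2$, so they are trivial in $\Gamma$.

The current $B_n$ has compact support in the disjoint union of the sets $W_A$. Let $A=\langle\gamma\rangle$. A partition of unity provides a locally Lipschitz map $W_A\to\R/\mathbb Z$ which has degree $k$ on every loop with monodromy $\gamma^k$. It pushes the $2$-current $B_n\rstr W_A$ to zero. Hence the degrees of the loops of $\sigma_n'+\sigma_n''$ in $W_A$ add up to zero. Multiplying by $[\gamma]$ and summing over $A$ shows that the left side of (\ref{sum}) vanishes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tiling}]
By Corollary~\ref{nonempty}, $Y$ has a component. If some component is closed, Lemma~\ref{fuchsian}(1) shows that $Y$ is nodal of type $\Sigma$ with multiplicity one.

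Otherwise fix an $n$ for which both lemmas hold. Each $N_j$ has geodesic boundary, has the same area as $Y_j$, and maps to $\Sigma$ by an orientation preserving local isometry. By Lemma~\ref{cancel}, the image of $\sum m_j\cur{N_j}$ is a cycle. It thus equals $k\cur\Sigma$ for an integer $k$, and $k\area(\Sigma)=\sum m_j\area(Y_j)$. By (\ref{area-bound}), $k=1$.

So every $m_j$ equals one, the interiors of the $N_j$ embed disjointly, and their closures cover $\Sigma$. Each boundary point has a half disc neighborhood in its $N_j$, and overlaps are impossible. Hence boundary geodesics neither cross one another nor meet the embedded interiors. Their union is a family of disjoint simple closed geodesics whose complement is homeomorphic to $Y$.

In both cases $\mass(T\rstr Y)=V_0\ge\mass(T)$, and so $T=\cur Y$.
\end{proof}

\section{The Classification Theorem}\label{sect-main}

\begin{thm}\label{main}
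Let $\Sigma$ be a closed oriented surface of genus at least two. An integral current space is a spherical Plateau solution of $\Sigma$ if and only if it admits a current preserving isometry to $\mathcal P(Y)$ for some nodal surface $Y$ of type $\Sigma$.
\end{thm}

\begin{rmrk}
Theorem~\ref{tiling} already determines the length metric of a solution. To find the distance itself one must rule out shortcuts through elements of $G$ which do not preserve a leaf. The following lemma does so.
\end{rmrk}

\begin{lem}\label{orth}
Two distinct leaves in $\Sp_\omega$ which project into $Y$ are orthogonal in $H_\omega$.
\end{lem}

\begin{proof}
Let $f=(f_n)$ define the component $Y_j$, and let $h_n$ be as in Lemma~\ref{fuchsian}. Every open arc of $S^1$ contains both fixed points of some hyperbolic element $\lambda\in\Lambda_j$. A fixed point of $\rho_n(\lambda)$ is sent to one of them by $h_n$. By (\ref{semi}), it is sent within $o(1)$ of one of them by $U_{f_n}$. Apply this to finitely many short disjoint arcs spread finely around the circle. Since both maps are monotone of degree one, it follows that $\|h_n-U_{f_n}\|_\infty=o(1)$. So, uniformly over arcs $I$,
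\begin{equation}\label{arcs}
\mu_{f_n}(h_n^{-1}I)\le|I|/2\pi+o(1).
\end{equation}
In particular every interval complementary to the limit set of $\rho_n(\Lambda_j)$ has $\mu_{f_n}$-measure $o(1)$, uniformly.

After translating, the two leaves pass through $f$ and $f'=\gamma g$, where $g$ is the point chosen to define a component $Y_k$ and $\gamma=(\gamma_n)\in G$. It suffices to find, for each $\eta>0$, sets $J_n\subset S^1$ with
\begin{equation}\label{singular}
\mu_{f_n}(J_n)\le\eta+o(1),\qquad\mu_{f'_n}(S^1\setminus J_n)\le\eta+o(1).
\end{equation}
Indeed, the Cauchy--Schwarz inequality then gives $\int|f_nf_n'|\,d\nu=o(1)$. All other points of the two leaves are obtained by multiplying $f_n$ and $f'_n$ by uniformly bounded functions.

Suppose first that the hulls $\Delta_j$ and $\gamma_n\Delta_k$ differ for most $n$. (In the closed case both hulls are $\D$.) By the proof of Theorem~\ref{tiling} they have disjoint interiors, so a boundary geodesic of $\Delta_j$ separates them. Let $J_n$ be the interval behind this geodesic. It is complementary to the first limit set, and the interior of $S^1\setminus J_n$ misses the second. Thus (\ref{singular}) follows from (\ref{arcs}) applied to $f$ and to $g$.

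Suppose instead that the hulls agree for most $n$. The interiors of the surfaces $N_j$ embed disjointly in $\Sigma$, so $j=k$, $g=f$, and $\gamma_n=\rho_n(\lambda_n)$ with $\lambda_n\in\Lambda_j$. Since the leaves are distinct, $\gamma\notin\Lambda_j$. So $\lambda_n$ leaves every finite subset of the discrete group $\Lambda_j$. For most $n$ there are then arcs $I_n,I_n'$ of length $\eta$ with $\lambda_n(S^1\setminus I_n)\subset I_n'$. By (\ref{arcs}) and the equivariance of $h_n$, the sets $J_n=h_n^{-1}I_n'$ satisfy (\ref{singular}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $(X,d,T)$ be a solution. The distance between two points of $Y$ is the least angle between their lifts to $\Sp_\omega$. For lifts on one leaf this angle is given by Lemma~\ref{leaves}(1). For lifts on different leaves it is $\pi/2$, by Lemma~\ref{orth}. So $d=\arccos\Xi(d_h)$ on $Y$. This metric is complete, and $T=\cur Y$ by Theorem~\ref{tiling}. Hence $X=\bar X=Y$, and the solution is $\mathcal P(Y)$.

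For the converse, first let $Y$ be closed, and write $Y=\D/\Gamma$. Following \cite{BCG91}, for $s>1$ let $F_s(x)\in S^\infty$ be the normalization of the vector $(e^{-s\,d_h(x,\gamma0)/2})_{\gamma\in\Gamma}$. This map is equivariant and Lipschitz. The squared Hilbert--Schmidt norm of its differential is at most $s^2/4$ almost everywhere. So it defines a cycle representing $\Sigma$ of mass at most $s^2V_0$.

As $s\downarrow1$, the measures $\sum_\gamma F_s(x)(\gamma)^2\delta_{\gamma0}$ converge on the closed disc to the visual measure of $x$ \cite{Patterson} \cite{Sullivan}. By (\ref{Xi}) it follows that $\langle F_s(x),F_s(y)\rangle\to\Xi(d_h(x,y))$, locally uniformly. When $d_h(x,y)$ is large, split the sum defining this inner product along the bisector of $x$ and $y$. Each half plane subtends a small angle at the opposite point, so the inner product is uniformly small for $s$ near one. Consequently the pulled back distances on $Y$ converge uniformly to $\arccos\Xi(d_h)$. By Lemma~\ref{uniform}, $\mathcal P(Y)$ is a solution.

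Now let $Y$ have cusps. Open each node to a geodesic of length $1/k$, keeping the other Fenchel--Nielsen coordinates fixed, to obtain closed surfaces $Y^k$. Let $K\subset Y$ be the complement of small cusp neighborhoods. It embeds in $Y^k$ with metric tensors converging to that of $Y$, and the collars about the short geodesics become arbitrarily long. So the functions $\arccos\Xi(d_h)$ of $Y^k$ converge uniformly on $K\times K$ to that of $Y$. By Lemma~\ref{uniform} and the equality of the total areas,
\[
\limsup_{k\to\infty}d_{\mathcal F}(\mathcal P(Y^k),\mathcal P(Y))\le\tfrac14\area(Y\setminus K).
\]
The right side is arbitrarily small. A diagonal choice among the minimizing sequences for the $\mathcal P(Y^k)$ is therefore a minimizing sequence converging to $\mathcal P(Y)$.
\end{proof}

\section{Further Applications}

\begin{cor}\label{stability}
For each $\eps>0$ there is $\delta>0$, depending only on $\eps$ and the genus, with the following property. If a cycle $C$ represents $\Sigma$ and $\mass(C)\le\frac\pi4|\chi(\Sigma)|+\delta$, then $d_{\mathcal F}(C,\mathcal P(Y))<\eps$ for some nodal surface $Y$ of type $\Sigma$.
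\end{cor}

\begin{proof}
A sequence of counterexamples with $\delta\to0$ is minimizing and has diameters at most $\pi$. By Wenger's Compactness Theorem a subsequence converges, which contradicts Theorem~\ref{main}.
\end{proof}

\begin{example}
Pinch all the curves of a pants decomposition of a surface of genus $g$. The resulting solution consists of $2g-2$ thrice punctured spheres, each of mass $\pi/4$, at mutual distance $\pi/2$. It is bounded and complete but not compact. Hence no sequence of cycles converging to it has a compact Gromov--Hausdorff limit.
\end{example}

\begin{rmrk}
Corollary~\ref{stability} applies to surfaces of any genus which nearly minimize entropy. Let a closed oriented Riemannian surface $N$ map to $\Sigma$ with degree one, and let $h$ be the exponential growth rate of the induced $\Gamma$-cover. For $s>h$, the map $F_s$ built from the distance of that cover defines a cycle representing $\Sigma$ of mass at most $s^2\area(N)/8$. If $s^2\area(N)$ is close to $2\pi|\chi(\Sigma)|$, this cycle is close to some $\mathcal P(Y)$, however many handles $N$ has.
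\end{rmrk}

\begin{rmrk}
The proof of Corollary~\ref{stability} gives no rate for $\delta$. It would be interesting to find one, and to classify the solutions for multiples of the fundamental class. For those classes the area count in Theorem~\ref{tiling} no longer prevents components from overlapping in $\Sigma$.
\end{rmrk}

\end{document}
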